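\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\pt}{\Spec k}
\newcommand{\step}[1]{\medskip\noindent Step #1 :}

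\begin{document}

\title{Equivariant Algebraic Cobordism of a Point over an Arbitrary Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a diagonalizable group scheme over a field $k$ and let $\Omega^G(-)$ be C.~L.~Liu's equivariant algebraic cobordism theory. Liu proved that the equivariant Lazard ring $\LL_G$ surjects onto $\Omega^G(\pt)$ in characteristic zero. We prove that $\LL_G\to\Omega^G(\pt)$ is an isomorphism for every $k$ and every $G$. No prime is inverted, and $G$ may be non-reduced. We also prove that $\Omega^G(X)\cong\LL_G\otimes_{\LL}\Omega(X)$, over any field, whenever $G$ acts trivially on $X$.
\end{abstract}

\maketitle

\centerline{\sc Contents}
\medskip
\noindent\begin{tabular}{ll}
\S 1. & Introduction\\
\S 2. & Notations and assumptions\\
\S 3. & Preliminaries\\
\S 4. & A presentation of the equivariant algebraic cobordism theory\\
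\S 5. & Basic properties\\
\S 6. & Split tori\\
\S 7. & Diagonalizable groups\\
\S 8. & The equivariant algebraic cobordism ring of a point\\
& References
\end{tabular}

\section{Introduction}

The algebraic cobordism theory $\Omega(-)$ of Levine and Morel is defined over any field $k$. Its generators are smooth varieties carrying line bundles, with coefficients in the Lazard ring $\LL$. In characteristic zero, the map $\LL\to\Omega(\pt)$ is an isomorphism (Theorem 4.3.7 in \cite{LM}).

In \cite{Liu}, Liu constructs an equivariant version $\Omega^G(-)$ for diagonalizable groups $G$. The coefficients now lie in the equivariant Lazard ring $\LL_G$ of Cole, Greenlees and Kriz \cite{CGK}. Assuming that $k$ has characteristic zero and contains enough roots of unity, Liu proves that $\LL_G\to\Omega^G(\pt)$ is surjective (Theorem 6.13 in \cite{Liu}). The map is shown to be bijective if, in addition, $\LL_G$ embeds in its completion at the Euler classes (Corollary 10.3 in \cite{Liu}). This last hypothesis already fails for the cyclic group of order 6 (Remark \ref{rmk six}).

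Hausmann \cite{Ha} has since identified $\LL_G$ with tom Dieck's equivariant cobordism ring. For $k=\mathbb C$, this result and Liu's realization map remove the hypothesis on the completion. Allen and Piessevaux \cite{AP} obtain the corresponding statement for the equivariant motivic spectrum $\mathrm{MGL}$ over $\mathbb C$.

In positive characteristic Liu's proof is not available, since it depends throughout on resolution of singularities and weak factorization. Haution \cite{Hau} computes a different, Borel type, cobordism ring of a point after inverting the characteristic. Without a group action, Buchanan \cite{Bu} has recently sketched a proof that $\LL$ is the cobordism ring of a finite-dimensional noetherian local ring in Annala's theory, whose cycles are derived schemes.

In this paper we remove all of the hypotheses from Liu's two statements (Theorem \ref{thm main} in the text) :

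\medskip
\noindent\textbf{Theorem 1.} {\it Let $k$ be any field and let $G$ be any diagonalizable group scheme of finite type over $k$. Then the canonical ring homomorphism
$$\LL_G\to\Omega^G(\pt)$$
is an isomorphism.}
\medskip

Groups such as $\mu_p$ in characteristic $p$ are included. The equivariant part of the proof works over any base (Theorem \ref{thm relative} in the text) :

\medskip
\noindent\textbf{Theorem 2.} {\it Let $k$ and $G$ be as above, and let $X$ be a reduced quasi-projective $k$-scheme with trivial $G$-action. Then the canonical map
$$\kappa_G:\LL_G\otimes_{\LL}\Omega(X)\to\Omega^G(X)$$
is an isomorphism.}
\medskip

Theorem 2 reduces Theorem 1 to the equality $\Omega(\pt)=\LL$. We need it for smooth cycles, and we include a full proof which does not rely on \cite{Bu}.

The paper is organized as follows. Sections \ref{sect notation} and \ref{sect prelim} contain our conventions and the facts about $\LL_G$ that we quote. In section \ref{sect presentation} we show that the infinite sums in Liu's definition are finite in every characteristic. We then rewrite $\Omega^G(X)$ in terms of the Lazard rings of equivariant Picard groups, in the spirit of Hausmann's global approach. Section \ref{sect basic} treats blow ups, projective bundles and Chern classes, using degenerations from \cite{LP}.

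In section \ref{sect tori} we prove Theorem 2 for tori. The tools are algebraic forms of tom Dieck's localization \cite{tD} and of the operator $\Gamma$ of Conner and Floyd \cite{CF}, which Sinha \cite{Si} used to divide by Euler classes. In section \ref{sect diag} we pass to all $G$ by resolving certain cyclic quotient singularities with weighted blow ups. Resolutions of this kind go back to Fujiki \cite{Fj}; see \cite{Be} and \cite{Buo} for positive characteristic, and \cite{Wl} for the description of weighted blow ups by torus actions.

In section \ref{sect point} we show that the graded pieces of $\Omega(\pt)/\LL$ have bounded exponent and are divisible by every prime. The first point adapts the proof of Riemann--Roch without denominators (section 15.3 in \cite{Fu}). For the second we use cyclic powers away from the characteristic, following an idea of Quillen \cite{Qu} (see also \cite{Vi}), and jets at the characteristic. Quotient singularities are avoided by the slicing method of Kresch and Vistoli \cite{KV}.

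\section{Notations and assumptions}\label{sect notation}

Throughout, $k$ is a field and $G$ is a finite product of copies of $\Gm$ and of groups $\mu_m$. Its character group is $G^*$. Every representation of $G$ is a sum of characters, so the definition of $\Omega^G(-)$ in \cite{Liu} applies without change. All groups considered in \cite{Liu} are of this form. We fix a complete flag, that is, a sequence $\alpha_1,\alpha_2,\dots$ in which each character occurs infinitely often, with $\alpha_1$ trivial.

A \emph{$G$-variety} will be a smooth quasi-projective $k$-scheme with a $G$-action. It is \emph{$G$-irreducible} if it is non-empty and not a disjoint union of two non-empty invariant open subschemes. A \emph{$G$-variety over $X$} comes with an equivariant projective morphism to the reduced quasi-projective $G$-scheme $X$.

Bundles are equivariant, and subschemes and sections are invariant. We usually omit pull-backs from the notation. A character $\chi$ also denotes the trivial line bundle with $G$ acting on the fibers through $\chi$. The bundle of lines in $E$ is $\PP(E)$. We call $E$ \emph{flagged} if it has a filtration by subbundles whose successive quotients are line bundles. A \emph{multiprojective bundle} over $Y$ is a product $\PP(E_1)\times_Y\dots\times_Y\PP(E_m)$, with $m\ge0$.

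We use the following standard facts about a $G$-variety $Y$.
\begin{itemize}
\item[(G1)] $Y$ embeds equivariantly in the projective space of a representation. (Linearize an ample bundle for the torus factor by Theorem 1.6 in \cite{Su}, and take its norm along the finite factor.) Hence every line bundle is $M\otimes N^{-1}$, where $M$ and $N$ are restrictions of $\cO(1)$ under such embeddings.
\item[(G2)] For a closed subgroup scheme $H\subseteq G$, the fixed scheme $Y^H$ is smooth, and its tangent bundle is the $H$-invariant part of that of $Y$ (Proposition A.8.10 in \cite{CGP}).
\item[(G3)] If $Y$ is $G$-irreducible, then $\Pic^G\PP(E)$ is generated by $\Pic^GY$ and $\cO(1)$.
\end{itemize}

\section{Preliminaries}\label{sect prelim}

Let $A$ be a finitely generated abelian group. We recall the equivariant formal group laws of \cite{CGK} for the compact group dual to $A$, with the conventions of section 2 in \cite{Ha}.

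An \emph{$A$-formal group law} over a ring $B$ is a complete topological $B$-algebra $R$ with the following data: a cocommutative and coassociative coproduct $\Delta$; continuous $B$-algebra maps $\theta(a):R\to B$ for $a\in A$; and a non-zero-divisor $y$ generating $\ker\theta(0)$. One requires that $\theta(0)$ is a counit, that $\theta(a+b)=(\theta(a)\otimes\theta(b))\Delta$, and that the finite products of the ideals $\ker\theta(a)$ define the topology. Put $l_a=(\theta(a)\otimes1)\Delta$. The \emph{Euler class} of $a$ is $e(a)=\theta(a)(y)$, so $e(0)=0$.

Let $\LL(A)$ be the ring carrying the universal law. Thus $\LL(0)=\LL$ and $\LL(G^*)=\LL_G$. A homomorphism $A'\to A$ induces a map $\LL(A')\to\LL(A)$ preserving Euler classes. It classifies the completion of $R$ at the products of the ideals $\ker\theta(a)$ with $a$ in the image of $A'$. We quote three results.
\begin{itemize}
\item[(L1)] If $A'\to A$ is onto, then so is $\LL(A')\to\LL(A)$. The kernel is generated by the $e(a)$, where $a$ runs through any set of generators of $\ker(A'\to A)$ (section 2.4 in \cite{Ha}).
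\item[(L2)] If $a$ has infinite order, then $e(a)$ is a non-zero-divisor (Theorem A and section 1.1 in \cite{Ha}).
\item[(L3)] $\LL(A)$ is a free $\LL$-module (Theorem A in \cite{Ha} and Theorem 5.3 in \cite{Co}).
\end{itemize}
We extend $\LL(-)$ to all abelian groups by filtered colimits, and (L1) remains true. By (L1), the elements $a$ for which $e(a)$ lies in a given ideal form a subgroup. Moreover,
\begin{equation}\label{eq sum}
e(a+b)=e(a)+e(b)+u\,e(a)e(b)\quad\text{for some }u\in\LL(A).
\end{equation}
Indeed, we may take $a,b$ to be a basis of $\Z^2$. By (L1), $e(a+b)-e(a)-e(b)=e(b)v$ for some $v$. By (L2), $v$ maps to zero in $\LL(\Z^2/\Z a)$, so it is a multiple of $e(a)$.

From now on, $R$ is the universal $G^*$-formal group law. The elements $y_i=\prod_{j\le i}l_{\alpha_j}y$ form a topological basis of $R$ over $\LL_G$. The structure constants are defined by
$$y_iy_j=\sum_s b^{i,j}_sy_s,\qquad l_\alpha y_i=\sum_sd(\alpha)^i_sy_s,\qquad\Delta y_i=\sum_{s,t}f^i_{s,t}\,y_s\otimes y_t.$$
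Fix a homomorphism $G^*\to A$ and a commutative $\LL_G$-algebra $B$. For a function $c:A\to B$, put $V^i(a)=\prod_{j\le i}c(a+\alpha_j)$. We call $c$ \emph{nilpotent} if, for each $a$, we have $V^i(a)=0$ for large $i$. Liu's axiom \textbf{(EFGL)} consists of the equations
\begin{gather*}
V^i(a)V^j(a)=\sum_sb^{i,j}_sV^s(a),\qquad V^i(a+\alpha)=\sum_sd(\alpha)^i_sV^s(a),\\
V^i(a+b)=\sum_{s,t}f^i_{s,t}V^s(a)V^t(b).
\end{gather*}

\begin{lemma}\label{lemma dictionary}
The following data correspond bijectively, naturally in $A$ and $B$, in such a way that $c(a)=\vartheta(a)(y)=\rho(e(a))$.
\begin{enumerate}
\item Nilpotent functions $c:A\to B$ satisfying $c(0)=0$ and {\rm\textbf{(EFGL)}}.
\item Families of continuous $\LL_G$-algebra maps $\vartheta(a):R\to B$, for $a\in A$, which extend $\theta$ and satisfy $\vartheta(a+b)=(\vartheta(a)\otimes\vartheta(b))\Delta$.
\item $\LL_G$-algebra maps $\rho:\LL(A)\to B$ such that $\rho\circ e$ is nilpotent.
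\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $A$ is finitely generated. Given $c$, the formula $\vartheta(a)(y_i)=V^i(a)$ defines a continuous linear map. The first equation of \textbf{(EFGL)} says that it is multiplicative, and the third gives the rule for $\vartheta(a+b)$. Since $c(0)=0$, the map $\vartheta(0)$ is the counit. The second equation at $a=0$ then says that $\vartheta$ extends $\theta$. Conversely, given $\vartheta$, we have $\vartheta(a+\alpha)=\vartheta(a)l_\alpha$, and hence $\vartheta(a)(y_i)=V^i(a)$. Applying $\vartheta$ to the definition of the structure constants gives \textbf{(EFGL)}.

A map $\rho$ is the same as an $A$-formal group law $R'$ over $B$ whose completion at the ideals $(y_i)$ is $R\hat\otimes B$. Nilpotence means that each $\ker\theta(a)$ contains some $y_i$. Any product of elements $y_i$ divides some $y_j$, so this holds exactly when the ideals $(y_i)$ already define the topology of $R'$. In that case $R'=R\hat\otimes B$, and the remaining structure is a family as in (2).
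\end{proof}

By naturality in $B$, the image of $\rho$ is the subalgebra generated by the values of $c$. Suppose also that $c$ and $c'$ take values in commutative algebras of operators on two modules. Then a linear map which intertwines $c$ and $c'$ intertwines $\rho$ and $\rho'$. To see this, apply the lemma to the algebra of intertwined pairs of operators.

\begin{rmk}\label{rmk six}
Let $G=\mu_6$, let $a,b\in G^*$ have orders $2$ and $3$, and let $I\subseteq\LL_G$ be generated by the Euler classes. Put $x=e(a)e(b)$. By (\ref{eq sum}), both $2x$ and $3x$ lie in $xI$. So $x\in xI$, and $x$ maps to zero in the $I$-adic completion. But $x\ne0$, as its image in the representation ring under the multiplicative law is a unit times $(1-a)(1-b)$.
\end{rmk}

\section{A presentation of the equivariant algebraic cobordism theory}\label{sect presentation}

We recall the definition from section 4 of \cite{Liu}. A cycle $[Y\to X,L_1,\dots,L_r]$ consists of a $G$-irreducible $G$-variety over $X$ and line bundles on it. The operator $c(L)$ appends $L$ to the list. One also allows the infinite Chern class operators
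$$\sum_Ia_IV^{i_1}_{S_1}(L_1)\cdots V^{i_r}_{S_r}(L_r),\qquad a_I\in\LL_G.$$
Here each $S$ is a fixed finite set, and $V^i_S(L)$ is the product of the $c(L\otimes\alpha_j)$ with $j\le i$ and $j\notin S$ (it is zero if $i<\max S$). The $\LL_G$-module $\Omega^G(X)$ is generated by the formal sums obtained by applying such an operator to $[\mathrm{id}_Y]$ and pushing forward to $X$.

The relations are \textbf{(EFGL)} and the axiom \textbf{(Sect)}, which says that $c(\cO(D))[\mathrm{id}_Y]=[D\to Y]$ for a smooth divisor $D$. They are closed under projective push-forward, smooth pull-back, products and the operators above. For the trivial group one recovers $\Omega(X)$, in any characteristic (Proposition 9.3 in \cite{Liu}).

\begin{defn}
For a $G$-irreducible $G$-variety $Y$, let $\cC(Y)$ be the $\LL_G$-algebra $\LL(\Pic^GY)$. Let $\cB^G(X)$ be the abelian group generated by symbols $\int_Yf$, where $Y$ is a $G$-irreducible $G$-variety over $X$ and $f\in\cC(Y)$. The symbols are additive in $f$, invariant under isomorphisms over $X$, and subject to
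\begin{equation}\label{eq sect}
\int_Ye(\cO(D))f=\int_Df\qquad\text{for every smooth divisor }D\subseteq Y.
\end{equation}
For a general $Y$, we let $\cC(Y)$ be the product, and $\int_Y$ the sum, over the $G$-irreducible components.
\end{defn}

\begin{lemma}\label{lemma zero locus}
Let $E$ be a flagged bundle on $Y$ with quotients $L_1,\dots,L_r$. Let $s$ be a section of $E$ transverse to the zero section, with zero scheme $Z$, possibly empty. Then
$$\int_Ye(L_1)\cdots e(L_r)f=\int_Zf.$$
Similarly, $c(L_1)\cdots c(L_r)[\mathrm{id}_Y]=[Z\to Y]$ in $\Omega^G(Y)$.
\end{lemma}

\begin{proof}
Let $\pi:W\to Y$ be the bundle of complete flags in $E$, with tautological subbundles $\cF_i$. Let $W_i$ be the zero scheme of the image of $s$ in $E/\cF_i$. It is smooth of codimension $r-i$: over $Z$ this follows from the transversality of $s$, and elsewhere it follows by varying the flag. Moreover $W_{i-1}$ is cut out in $W_i$ by a section of $\cF_i/\cF_{i-1}$. So, with $\sigma=\prod_ie(\cF_i/\cF_{i-1})$, we have $\int_W\sigma g=\int_{\pi^{-1}Z}g$ for all $g$.

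The given flag $(E_j)$ is a section $Y\to W$. It is reached by imposing successively $\cF_1\subseteq E_{r-1},\dots,\cF_1\subseteq E_1$, then $\cF_2\subseteq E_{r-1}$, and so on. Each condition defines a divisor in the previous locus which is smooth over $Y$. Hence $\delta=\prod_{i<j}e((\cF_i/\cF_{i-1})^\vee\otimes L_j)$ satisfies $\int_W\delta g=\int_Yg$, and likewise over $Z$. Therefore
$$\int_Ye(L_1)\cdots e(L_r)f=\int_W\sigma\delta f=\int_{\pi^{-1}Z}\delta f=\int_Zf.$$
Only (\ref{eq sect}) was used, so the same proof works in $\Omega^G(Y)$ with \textbf{(Sect)}.
\end{proof}

\begin{prop}\label{prop presentation}
There is an isomorphism $\Omega^G(X)\cong\cB^G(X)$ of $\LL_G$-modules which sends $[Y\to X,L_1,\dots,L_r]$ to $\int_Ye(L_1)\cdots e(L_r)$.
\end{prop}

\begin{proof}
Let $\cE(Y)$ be the commutative algebra of operators on $\Omega^G(Y)$ generated by the infinite Chern class operators. Let $\mathfrak n_Y\subseteq\cC(Y)$ be the largest ideal on which $\int_Y$ vanishes.

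\medskip\noindent Claim : The functions $c:\Pic^GY\to\cE(Y)$ and $e:\Pic^GY\to\cC(Y)/\mathfrak n_Y$ are nilpotent.

We treat $c$, the proof for $e$ being identical. Write $L=M\otimes N^{-1}$ as in (G1). The homogeneous coordinates are sections of bundles $M\otimes\chi_i$ with no common zero. Lemma \ref{lemma zero locus}, applied to every $G$-variety over $Y$, gives $\prod_ic(M\otimes\chi_i)=0$. Similarly $\prod_jc(N\otimes\psi_j)=0$ for some characters $\psi_j$.

By Remark 5.2 and Proposition 5.3 in \cite{Liu}, which are formal consequences of \textbf{(EFGL)}, the bundles whose Chern class lies in a given ideal form a subgroup. So every prime ideal contains some $c(L\otimes\chi_i\psi_j^{-1})$, and the product of these elements is nilpotent. Any given power of this product divides $V^n_S(L)$ for large $n$. \hfill$\triangle$

\medskip
The proof shows that $V^n_S(L)=0$ for large $n$. The terms with $i_1\ge n$ of an infinite operator sum to the composite of $V^n_{S_1}(L_1)$ with another infinite operator. Treating the indices in turn, we see that every infinite operator equals a finite subsum. So cycles generate $\Omega^G(X)$.

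By the claim and Lemma \ref{lemma dictionary}, the function $e$ satisfies \textbf{(EFGL)} in $\cC(Y)/\mathfrak n_Y$, and its values generate this $\LL_G$-algebra. Hence the stated formula defines a surjection $\Omega^G(X)\to\cB^G(X)$. Lemma \ref{lemma dictionary} also gives maps $\rho_Y:\cC(Y)\to\cE(Y)$, compatible with push-forward. Sending $\int_Yf$ to the push-forward of $\rho_Y(f)[\mathrm{id}_Y]$ respects (\ref{eq sect}), and defines a left inverse.
\end{proof}

We identify $\Omega^G(X)$ with $\cB^G(X)$. Then $\cC(Y)$ acts on $\Omega^G(Y)$ by multiplying the integrand. Every homomorphism $G\to G'$ induces a restriction map $\Omega^{G'}(X)\to\Omega^G(X)$. For $G'=\{1\}$ this defines $\kappa_G$. We write $[Y]=\int_Y1$, and we let $I(Y)\subseteq\Omega^G(X)$ be the image of $\int_Y$.

\section{Basic properties}\label{sect basic}

\begin{lemma}\label{lemma finite field}
If Theorem 1 holds for infinite fields, then it holds for all fields. The same is true of Theorem 2.
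\end{lemma}

\begin{proof}
Let $k'/k$ be a separable extension of degree $d$. We can extend scalars to $k'$, and we can regard $k'$-varieties as $k$-varieties. The composite of these operations is multiplication by $d$. Indeed, $Y_{k'}$ is a smooth divisor of class $\cO(d)$ in $Y\times\PP^1$. With $h=e(\cO(1))$, equation (\ref{eq sum}) gives $e(\cO(d))\equiv dh$ modulo $h^2$. So $\int_{Y_{k'}}f=d\int_Yf$ by (\ref{eq sect}).

Both operations act on the kernel and the cokernel of the map in question. These groups commute with increasing unions of fields, because each generator and each relation is defined at a finite stage. A finite field has an infinite extension which is a union of extensions of $2$-power degree, and likewise for $3$. So each element of the kernel or cokernel is killed by a power of $2$ and by a power of $3$.
\end{proof}

\emph{In the proofs below we assume that $k$ is infinite and that $G$ acts trivially on $X$.} The next statement is a form of the blow up relation (Lemma 5.1 in \cite{LP}).

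\begin{lemma}\label{lemma blow up}
Let $\tilde Y$ be the blow up of $Y$ along a smooth nowhere dense subscheme $Z$ with normal bundle $N$. There is $u\in\cC(\PP(N))$ such that, for all $f\in\cC(Y)$,
$$\int_Yf=\int_{\tilde Y}f+\int_{\PP(N\oplus\cO)}f+\int_{\PP(N)}uf.$$
\end{lemma}

\begin{proof}
In the blow up of $Y\times\PP^1$ along $Z\times0$, the fiber $Y$ over $\infty$ is linearly equivalent to $\tilde Y+\PP(N\oplus\cO)$. These two divisors meet transversally along $\PP(N)$. Apply (\ref{eq sum}) and (\ref{eq sect}).
\end{proof}

\begin{lemma}\label{lemma flagged}
If $E$ is a flagged bundle on $Y$, then $I(\PP(E))\subseteq I(Y)$.
\end{lemma}

\begin{proof}
We use induction on the rank $r$, the case $r=1$ being trivial. Let $E'\subseteq E$ be the member of the flag of corank one. The divisor $\PP(E')$ has class $\cO(1)\otimes E/E'$. By (G3) and (L1), $\cC(Y)$ surjects onto $\cC(\PP(E))$ modulo the Euler class of this divisor. Since $I(\PP(E'))\subseteq I(Y)$, it is enough to consider $\int_{\PP(E)}f$ with $f\in\cC(Y)$.

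On $Y\times\PP^1$, the kernel of $E\to(E/E')|_{Y\times0}$ is a bundle which restricts to $E$ over $\infty$ and to $E'\oplus E/E'$ over $0$. By (\ref{eq sect}), these two bundles give the same integral. The same applies to any subbundle, so we may assume $E=L_1\oplus\dots\oplus L_r$.

If $r=2$, apply Lemma \ref{lemma blow up} to $\PP(L_1)\subseteq\PP(E)$. The blow up and $\PP(N\oplus\cO)$ are both isomorphic to $\PP(E)$ over $Y$. Hence $\int_{\PP(E)}f=-\int_Yuf$.

If $r\ge3$, put $P=\PP(L_1\oplus L_2)$ and consider the following smooth divisors in $\PP(E)\times_YP$ :
\begin{gather*}
H=\PP_P(\cO_P(-1)\oplus L_3\oplus\dots\oplus L_r),\\
D_1=\PP_P(L_2\oplus\dots\oplus L_r),\qquad D_2=\PP(E)\times_Y\PP(L_1)\cong\PP(E).
\end{gather*}
The classes of $D_1$ and $D_2$ are $\cO_{\PP(E)}(1)\otimes L_1$ and $\cO_P(1)\otimes L_2$, and the class of $H$ is their product. By (\ref{eq sum}), $\int_{\PP(E)}f\in I(H)+I(D_1)$. By induction this is contained in $I(P)\subseteq I(Y)$.
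\end{proof}

Let $\Fil_d\subseteq\Omega^G(X)$ be the $\LL_G$-span of the classes $[Y]$ with trivial action and $\dim Y\le d$. For such a $Y$, let $\fa_Y\subseteq\cC(Y)$ be the ideal generated by the $e(L)$ with $L\in\Pic Y$. By (L1) and Bertini's theorem, it is generated by the $e(\cO(D))$ with $D$ a smooth divisor.

\begin{prop}\label{prop trivial action}
Suppose $G$ acts trivially on $Y$, $\dim Y\le d$ and $W\to Y$ is a multiprojective bundle. Then $I(W)\subseteq\Fil_d$, and $\int_W$ maps $\fa_Y\cC(W)$ into $\Fil_{d-1}$.
\end{prop}

\begin{proof}
We use induction on $d$. The second assertion follows from (\ref{eq sect}) and the induction hypothesis.

Every bundle on $Y$ becomes flagged after a sequence of blow ups along smooth nowhere dense centers. To see this, decompose it into eigenbundles, so that we may ignore the action. Let $E$ have rank at least two. A sufficiently ample twist $E(m)$ has its $1$-jets generated by global sections. By a dimension count, a general section is transverse to the zero section. On the blow up of its zero scheme it generates a line subbundle, and we continue with the quotient.

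Apply Lemma \ref{lemma blow up} to the preimages in $W$ of these centers. The error terms are integrals over multiprojective bundles on the centers, so they lie in $\Fil_{d-1}$. We may therefore assume that the bundles defining $W$ are flagged. Then $I(W)\subseteq I(Y)$ by Lemma \ref{lemma flagged}. Finally, for connected $Y$ we have $\Pic^GY=G^*\oplus\Pic Y$. So $\cC(Y)=\LL_G+\fa_Y$, and $I(Y)\subseteq\LL_G[Y]+\Fil_{d-1}$.
\end{proof}

In particular, the filtration of $\Omega(X)$ is exhaustive, and the image of $\kappa_G$ is $\bigcup_d\Fil_d$. For the rest of this section $G$ is trivial, $Y$ is smooth, and we consider operators on $\Omega(Y)$.

\begin{lemma}\label{lemma graded}
\begin{enumerate}
\item The operator $c(L)$ maps $\Fil_d$ into $\Fil_{d-1}$. The induced operator on the associated graded module is additive in $L$.
\item Let $E$ have rank $r$, let $\pi:\PP(E)\to Y$ be the projection, and put $\xi=e(\cO(1))$. For $q\in\cC(\PP(E))$, the operator $\pi_*q\pi^*$ preserves the filtration. If $q\equiv\xi^{r-1}$ modulo $\fa_Y$, it induces the identity on the associated graded module, and so is invertible.
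\end{enumerate}
\end{lemma}

\begin{proof}
All but the last sentence follows from Proposition \ref{prop trivial action} and (\ref{eq sum}). For the last sentence, after base change we must show $\int_{\PP(E)}q\equiv[Y]$ modulo $\Fil_{\dim Y-1}$. Blowing up as above, we may assume that $E$ is flagged, with quotients $L_i$ and $L_1\subseteq E$. We may change $q$ modulo $\fa_Y$, so we take $q=\prod_{i\ge2}e(\cO(1)\otimes L_i)$. Then $\int_{\PP(E)}q=[\PP(L_1)]=[Y]$ by (\ref{eq sect}).
\end{proof}

Let $E_1,\dots,E_m$ be bundles on $Y$. Choose a tower of projective bundles $\pi:W\to Y$, and flags of the $E_j$ on $W$. Let $x$ denote the Euler classes of the quotients. Put $\omega=\prod_i\xi_i^{r_i-1}$, with one factor for each level of the tower. By Lemma \ref{lemma graded}, the operator $t=\pi_*\omega\pi^*$ is the identity on the associated graded module.

Let $K$ be an $\LL$-algebra. Let $\Phi$ be a power series over $K$ which is symmetric in the variables belonging to each $E_j$. We define an operator on $K\otimes_\LL\Omega(Y)$ by
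$$\Phi(E_1,\dots,E_m)=t^{-1}\,\pi_*\,\omega\,\Phi(x)\,\pi^*.$$

\begin{prop}\label{prop Chern}
This operator is independent of the tower and the flags. These operators commute with each other, are compatible with projective push-forward, and are multiplicative in $\Phi$.
\end{prop}

\begin{proof}
First let $E$ have two flags on $Y$ itself, the first being $(\cF_j)$. Let $z_i$ and $z_i'$ be the Euler classes of the duals of their quotients $L_i$ and $L_i'$. On $\PP(E)$, the bundle $E(1)$ has a nowhere vanishing section, and $\xi-z_i$ is a multiple of $e(L_i(1))$. By Lemma \ref{lemma zero locus}, $\prod_i(\xi-z_i)$ acts as zero, and so does $\prod_i(\xi-z_i')$.

Write the difference of these polynomials in $\xi$ as $\sum_{j<r}b_jq_j$, where $q_j=\prod_{i\le j}(\xi-z_i)$ and $b_j\in\cC(Y)$. Suppose $b_0,\dots,b_{j-1}$ act as zero on $\Omega(Y)$, and let $p:\PP(\cF_{j+1})\to Y$ be the projection. On $\PP(\cF_{j+1})$, the $q_i$ with $i>j$ act as zero. Hence $b_j\,p_*q_jp^*=0$, and $b_j$ acts as zero by Lemma \ref{lemma graded}. So symmetric polynomials in the $z_i$ and in the $z_i'$ give the same operators. Applying this to $E^\vee$, we get the same statement for the $e(L_i)$ and $e(L_i')$.

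Operators of the form $\pi_*f\pi^*$, with $\pi$ smooth and projective, compose by taking fiber products over $Y$. So they commute, and they are compatible with push-forward. Given a second choice $(W',\omega',x')$, the first part shows that $\Phi(x)$ and $\Phi(x')$ act in the same way on $W\times_YW'$. Thus
$$t'\,\pi_*\omega\Phi(x)\pi^*=t\,\pi'_*\omega'\Phi(x')\pi'^*,$$
which is the independence. The same computation on $W\times_YW$ gives multiplicativity.
\end{proof}

For an extension of bundles we may use a flag passing through the subbundle. So the Whitney formula holds for these operators.

\section{Split tori}\label{sect tori}

In this section $T$ is a split torus, and $\Lambda_T\subseteq\Omega^T(X)$ is the image of $\kappa_T$.

\begin{lemma}\label{lemma division}
Suppose $T=T_0\times\Gm$ and $\tau$ is the second projection. Then multiplication by $e(\tau)$ is injective on $\Omega^T(X)/\Lambda_T$.
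\end{lemma}

\begin{proof}
For a $T$-variety $Y$ over $X$, put $Y^\sharp=(Y\times(\A^2-0))/\Gm$, where
$$\lambda\cdot(y,u,v)=((1,\lambda)y,\lambda u,\lambda v).$$
Let $T$ act by $(g,t)[y,u,v]=[(g,1)y,u,t^{-1}v]$. This is a Zariski locally trivial bundle over $\PP^1$ with fiber $Y$. It is projective over $X$ by (G1).

The same construction on line bundles gives a homomorphism $\Pic^TY\to\Pic^TY^\sharp$, and hence a ring homomorphism $f\mapsto f^\sharp$ from $\cC(Y)$ to $\cC(Y^\sharp)$. It is not $\LL_T$-linear. Since $\cO(D)^\sharp=\cO(D^\sharp)$, Proposition \ref{prop presentation} shows that
$$\Gamma\Big(\int_Yf\Big)=\int_{Y^\sharp}f^\sharp$$
defines an additive endomorphism of $\Omega^T(X)$.

The coordinate $u$ is an invariant section of $\tau^\sharp$. Its zero scheme is $Y$ with the original action, and each $L^\sharp$ restricts to $L$ on it. By (\ref{eq sect}), $\Gamma(e(\tau)x)=x$ for all $x$. If $T$ acts trivially on $Y$, then $Y^\sharp=\PP_Y(\cO\oplus\tau^{-1})$. So $\Gamma(\Lambda_T)\subseteq\Lambda_T$ by Proposition \ref{prop trivial action}, and the lemma follows.
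\end{proof}

\begin{prop}\label{prop torus surj}
The map $\kappa_T$ is surjective.
\end{prop}

\begin{proof}
Let $Y$ be a connected $T$-variety over $X$ and let $W\to Y$ be a multiprojective bundle. We show $I(W)\subseteq\Lambda_T$ by induction on $\dim Y$, for all split tori at once. Let $K\subseteq T$ be the scheme-theoretic kernel of the action on $Y$. If $K=T$, Proposition \ref{prop trivial action} applies. So assume $K\ne T$.

\step1 Reduction to the case where $T=T_0\times\Gm$ and $\tau$ is trivial on $K$.

Let $T'=(T/K)\times T$ act on $Y$ through the first factor, and let $\iota:T\to T'$ be the diagonal map. Decomposing into $K$-eigenbundles, we can write any bundle on $Y$ as $\bigoplus_jE_j\otimes\chi_j$, with $E_j$ equivariant for $T/K$ and $\chi_j\in T^*$. It is therefore the restriction of a $T'$-equivariant bundle. So $W$ is the restriction of a multiprojective bundle $W'$ for $T'$, and $\Pic^{T'}W'\to\Pic^TW$ is onto by (G3).

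By (L1), $I(W)=\iota^*I(W')$. As $\iota^*\Lambda_{T'}\subseteq\Lambda_T$, we may replace $T$ by $T'$. We take for $\tau$ a coordinate character of the non-trivial split torus $T/K$.

\step2 If $\mathfrak p\subseteq\LL_T$ is a prime ideal with $e(\tau)\notin\mathfrak p$, then $sI(W)\subseteq\Lambda_T$ for some $s\notin\mathfrak p$.

The characters $\chi$ with $e(\chi)\in\mathfrak p$ form a subgroup of $T^*$. It equals $(T/H)^*$ for a closed subgroup scheme $H$. Since $\tau$ is non-trivial on $H$, we have $H\not\subseteq K$. So $Y^H$ is smooth and nowhere dense.

Embed $Y$ as in (G1), with coordinates $x_i$ that are sections of $L\otimes\chi_i$. For $\gamma\in H^*$, let $Z_\gamma\subseteq Y$ be the zero scheme of the $x_i$ with $\chi_i|_H\ne\gamma$, and put
$$g_\gamma=\prod_{\chi_i|_H\ne\gamma}e(L\otimes\chi_i)\in\cC(Y).$$
Then $Y^H$ is the disjoint union of the $Z_\gamma$.

Let $\tilde W$ be the blow up of $W$ along $W|_{Z_\gamma}$, with exceptional divisor $D$, and let $f\in\cC(W)$. By Lemma \ref{lemma blow up} and the induction hypothesis for $Z_\gamma$,
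$$\int_Wg_\gamma f\equiv\int_{\tilde W}g_\gamma f\mod\Lambda_T.$$
On $\tilde W$, the equations of $Z_\gamma$ give sections of the bundles $L(-D)\otimes\chi_i$ with no common zero. By Lemma \ref{lemma zero locus}, every multiple of the product of their Euler classes has integral zero. This product is congruent to $g_\gamma$ modulo $e(\cO(D))$. Hence $\int_{\tilde W}g_\gamma f\in I(D)$. But $D$ is a multiprojective bundle over $Z_\gamma$, so we obtain $\int_Wg_\gamma f\in\Lambda_T$.

It remains to see that the ideal of $\cC(Y)$ generated by the $g_\gamma$ meets the image of $\LL_T-\mathfrak p$. Otherwise it lies in a prime ideal $\mathfrak P$ disjoint from that image. Then $\mathfrak P$ contains some $e(L\otimes\chi_i)$. Taking $\gamma=\chi_i|_H$, we see that it also contains some $e(L\otimes\chi_j)$ with $\chi_j|_H\ne\chi_i|_H$. So it contains $e(\chi_i\chi_j^{-1})$, which lies in $\LL_T-\mathfrak p$. This is a contradiction.

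\step3 Conclusion.

By step 2, $e(\tau)$ belongs to every prime ideal containing $\{s\in\LL_T:sI(W)\subseteq\Lambda_T\}$. So $e(\tau)^NI(W)\subseteq\Lambda_T$ for some $N$. Lemma \ref{lemma division} gives $I(W)\subseteq\Lambda_T$.
\end{proof}

\begin{prop}\label{prop torus inj}
The map $\kappa_T$ is injective.
\end{prop}

\begin{proof}
Let $K$ be obtained from $\LL_T$ by inverting the Euler classes of all non-trivial characters $\chi$. Each of them is a non-zero-divisor, and $\LL_T/e(\chi)$ is free over $\LL$, by (L1)--(L3). Hence the localization map
$$\LL_T\otimes_\LL\Omega(X)\to K\otimes_\LL\Omega(X)$$
is injective. We will factor it through $\kappa_T$.

The completion of $R$ at $y$ is $\LL_T[[y]]$, with the formal group law classified by $\LL\to\LL_T$. Let $g_\chi(y)$ be the image of $l_\chi y$ in it. This series has constant term $e(\chi)$, and it equals $y$ when $\chi$ is trivial.

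Let $Z$ be a connected variety with trivial action. Substituting the nilpotent operators $c(L)$ for $y$ gives a family as in Lemma \ref{lemma dictionary}(2), indexed by $\Pic^TZ=T^*\oplus\Pic Z$. So $\cC(Z)$ acts on $K\otimes_\LL\Omega(Z)$, compatibly with push-forward, and $e(\chi\otimes L)$ acts as $g_\chi(c(L))$.

Now let $Y$ be a $T$-variety over $X$, and let $Z$ be a connected component of $Y^T$, with structure map $p_Z:Z\to X$. Write its normal bundle as $\bigoplus_\chi\chi\otimes N_\chi$, where $\chi$ runs through non-trivial characters. Let $\varepsilon(Z,Y)$ be the operator of Proposition \ref{prop Chern} attached to the bundles $N_\chi$ and the series $\prod_\chi\prod_ig_\chi(x_{\chi,i})^{-1}$. Put
$$\phi\Big(\int_Yf\Big)=\sum_Zp_{Z*}\big(f\,\varepsilon(Z,Y)[\mathrm{id}_Z]\big)\in K\otimes_\LL\Omega(X).$$

We check (\ref{eq sect}) one component at a time. Write $\cO(D)|_Z=\chi\otimes L$. If $\chi$ is non-trivial, the section defining $D$ vanishes on $Z$. So $Z$ is a component of $D^T$, and $g_\chi(c(L))\varepsilon(Z,Y)=\varepsilon(Z,D)$ by the Whitney formula.

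If $\chi$ is trivial, then $D$ is transverse to $Z$ by (G2). In this case $c(L)[\mathrm{id}_Z]=[Z\cap D\to Z]$. The normal bundle of $Z\cap D$ in $D$ is the restriction of that of $Z$ in $Y$, so the contributions again agree.

Thus $\phi$ is well defined. If the action on $Y$ is trivial and $a\in\LL_T$, then $\phi(a[Y])=a\otimes[Y]$. So $\phi\circ\kappa_T$ is the localization map.
\end{proof}

\section{Diagonalizable groups}\label{sect diag}

The following notion will be used in this section and the next. The name follows \cite{Ko}.

\begin{defn}
A \emph{Seifert variety} over $X$ is a smooth $k$-scheme $U=\Spec_{\bar U}\cA$ of the following kind. The scheme $\bar U$ is projective over $X$, and $\cA$ is a $\Z$-graded $\cO_{\bar U}$-algebra of finite type with $\cA_0=\cO_{\bar U}$. Moreover, for some $w\ge1$, called a \emph{period}, the sheaf $\cA_w$ locally contains a unit.
\end{defn}

The grading is a $\Gm$-action on $U$, with quotient $\bar U$. For $v\in\bar U$, a homogeneous element of $\cA_v$ is either a unit or vanishes at every point above $v$. The degrees of the homogeneous units form a subgroup $m\Z$, and we call $m\ge 1$ the \emph{order} of $v$. The stabilizers above $v$ are $\mu_m$. Over the open set of points of order one, $U\to\bar U$ is a $\Gm$-torsor and $\bar U$ is smooth. Smooth closed invariant subschemes of $U$ are again Seifert varieties.

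A \emph{weighted cone} over a smooth variety $Z$ is a scheme $J=\Spec_Z\cS$, where the graded algebra $\cS$ is locally $\cO_Z[x_1,\dots,x_r]$, with $r\ge1$ and \emph{weights} $w_j=\deg x_j>0$. Let $J^\times$ be the complement of the zero section. If $Z$ is projective over $X$, then $J^\times$ is a Seifert variety, and any common multiple of the weights is a period.

\begin{prop}\label{prop weighted}
Let $m\ge2$. Let $U$ be a Seifert variety with all orders at most $m$, and with order one on a dense open set. Then the set $Z\subseteq\bar U$ of points of order $m$, with its reduced structure, is closed and smooth. There is a Seifert variety $U'$ with a projective morphism $\bar U'\to\bar U$ such that:
\begin{enumerate}
\item $U'$ agrees with $U$ over $\bar U-Z$, and all its orders are less than $m$.
\item The preimage of $Z$ in $U'$ is the support of a smooth divisor $J^\times$, where $J$ is a weighted cone over $Z$ with weights less than $m$. If $\cA_{-m}$ contains a global unit, this divisor is defined by a function of degree $-m$.
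\item The construction preserves closed immersions and products with smooth varieties. It is equivariant for any group scheme action on $U$ commuting with $\Gm$.
\end{enumerate}
\end{prop}

\begin{proof}
The order of a point is divisible by the orders of all nearby points. So $Z$ is closed, and the locus $O$ where the order divides $m$ is an open neighborhood of $Z$. Over $O$, let $\cR\subseteq\cA$ be the subalgebra generated by
$$\cA_{-m},\ \cA_0,\ \cA_1,\ \dots,\ \cA_{m-1}.$$
At a point of $O-Z$ there is a unit whose degree is a proper divisor of $m$. A power of it generates $\cA_m$, so $\cR=\cA$ there. We extend $\cR$ by setting $\cR=\cA$ on $\bar U-Z$.

Let $U'\subseteq\Spec\cR$ be the open set where some homogeneous element of positive degree does not vanish. Its quotient is $\bar U'=\Proj\cR_{\ge0}$, which is projective over $\bar U$ since $\cR$ is of finite type. At each point of $U'$ above $O$, some element of degree between $1$ and $m-1$ does not vanish. This gives the bound in (1). Part (3) holds because the definition of $\cR$ preserves surjections and commutes with flat base change.

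For the remaining statements we may assume that $k$ is algebraically closed. Let $v\in Z$ be a closed point and let $a\in\cA_v$ be a unit of degree $-m$. The reduced fiber of $U$ over $v$ is $\Spec k[a^{\pm1}]$. So the hypersurface $\{a=1\}$ has exactly one point above $v$, and it is smooth there. Its local ring $B=\cA_v/(a-1)$ is $\Z/m$-graded and finite over $B_0=\cO_{\bar U,v}$.

Choose a homogeneous regular system of parameters of $B$, and lift it to elements $x_1,\dots,x_d\in\cA_v$ of degrees $0\le w_j<m$. Then $\hat B=k[[x_1,\dots,x_d]]$. So the map $k[a^{\pm1},x_1,\dots,x_d]\to\cA_v$ becomes an isomorphism once each side is tensored with the completion of its part of degree zero.

In $k[a^{\pm1},x_1,\dots,x_d]$, a monomial of degree less than $m$ contains $a$ with a non-negative exponent. So the subalgebra corresponding to $\cR$ is the polynomial ring $k[a,x_1,\dots,x_d]$. Therefore $U'$ is smooth above $v$, and the preimage of $Z$ in $U'$ is the support of the smooth divisor $\{a=0\}$. The algebra $\cS=\cR/\cA_{-m}\cR$ satisfies
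$$\cS\otimes\hat\cO_{\bar U,v}=k[[x_j:w_j=0]]\,[x_j:w_j>0].$$
Hence $\Spec\cS_0=Z$ is smooth and $\cS_+/\cS_+^2$ is locally free. Lifting local homogeneous bases of this sheaf shows, over the original field, that $J=\Spec\cS$ is a weighted cone. Some $w_j$ is positive because $Z$ is nowhere dense.
\end{proof}

If $P$ is a $\mu_m$-variety over $X$, then $(P\times\Gm)/\mu_m$ is a Seifert variety with quotient $P/\mu_m$. It is smooth because $P\times\Gm$ is a torsor over it. Here $\cA_i$ is the eigensheaf of $\cO_P$ of degree $i$ modulo $m$. In particular $\cA_{-m}$ contains a global unit. The orders are those of the stabilizers in $\mu_m$.

\begin{thm}\label{thm relative}
For every field $k$, every $G$ and every $X$ with trivial action, $\kappa_G$ is an isomorphism.
\end{thm}

\begin{proof}
By Lemma \ref{lemma finite field}, we may keep $k$ infinite. We use induction on the number of finite cyclic factors of $G$, starting from Propositions \ref{prop torus surj} and \ref{prop torus inj}. Write
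$$G=G'\times\mu_m\subseteq\tilde G=G'\times\Gm,$$
and let $\tau$ be the second projection of $\tilde G$. By (L1), $\LL_G=\LL_{\tilde G}/e(\tau^m)$. So it is enough to show that the restriction map
$$\mathrm{res}:\Omega^{\tilde G}(X)/e(\tau^m)\to\Omega^G(X)$$
is bijective.

\step1 A smooth compactification of $\tilde G\times^GY$.

Let $Y$ be a $G$-irreducible $G$-variety over $X$. On $Y\times\PP^1$, let $\mu_m$ act by $\zeta(y,z)=(\zeta y,\zeta^{-1}z)$, and let $\tilde G$ act by $(g,t)(y,z)=(gy,tz)$. These actions commute, and the first is free on $Y\times\Gm$. Apply Proposition \ref{prop weighted} to the associated Seifert variety, successively for $m,m-1,\dots,2$.

At the end all orders equal one. So the final quotient is a (smooth) $\tilde G$-variety $\hat Y$ over $X$. The function $z^m$ gives a morphism $q:\hat Y\to\PP^1$. The open set $q^{-1}(\Gm)=\tilde G\times^GY$ is dense, and $q^{-1}(1)=Y$ as a $G$-variety.

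By Proposition \ref{prop weighted}(3), a smooth divisor $D\subseteq Y$ gives a smooth divisor $\hat D\subseteq\hat Y$ with $\hat D\cap Y=D$. If $G$ acts trivially on $Y$, then $\hat Y=Y\times\PP^1$. Indeed, by the same statement this reduces to the case of a point, where $q$ is a birational morphism of smooth projective curves.

\step2 Line bundles on $\hat Y$.

We have $\Pic^{\tilde G}(q^{-1}\Gm)=\Pic^GY$. A line bundle on $q^{-1}(\Gm)$ extends to an equivariant coherent sheaf on $\hat Y$, and the double dual of this sheaf is invertible. So $\Pic^{\tilde G}\hat Y\to\Pic^GY$ is onto.

If $L$ is in the kernel, a trivialization over $q^{-1}(\Gm)$ extends to a section of $L\otimes q^*\cO(N[0]+N[\infty])$ for large $N$. Hence the kernel is generated by bundles $\cO(C)$, where $C$ is an effective divisor, possibly singular, lying over $0$ or over $\infty$. By (L1), $\cC(\hat Y)\to\cC(Y)$ is onto, with kernel generated by the $e(\cO(C))$.

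\step3 The inverse map.

Put $h_0=e(q^*\cO([0]))$ and $h_\infty=e(q^*\cO([\infty]))$. The two bundles differ by $\tau^{\pm m}$, so $h_0\equiv h_\infty$ modulo $e(\tau^m)$. For $f\in\cC(Y)$, choose a lift $\hat f\in\cC(\hat Y)$ and put
$$\lambda\Big(\int_Yf\Big)=\int_{\hat Y}h_0\hat f\ \in\ \Omega^{\tilde G}(X)/e(\tau^m).$$
If $C$ lies over $\infty$, then $\cO(C)\oplus q^*\cO([0])$ has a nowhere vanishing section. By Lemma \ref{lemma zero locus}, all multiples of $h_0e(\cO(C))$ have integral zero. If $C$ lies over $0$, the same holds with $h_\infty$. So the formula does not depend on $\hat f$. It respects (\ref{eq sect}), since $e(\cO(\hat D))$ lifts $e(\cO(D))$. Thus $\lambda$ is well defined.

The group $G$ acts trivially on the target of $q$. So $h_0$ restricts to the Euler class of the smooth divisor $q^{-1}(1)=Y$, and $\mathrm{res}\circ\lambda$ is the identity. By the induction hypothesis, $\Omega^{\tilde G}(X)$ is additively generated by the $a[Y]$, with $a\in\LL_{\tilde G}$ and trivial action on $Y$. For these,
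$$\lambda(\mathrm{res}(a[Y]))=\int_{Y\times\PP^1}h_0a=a[Y].\qedhere$$
\end{proof}

\section{The equivariant algebraic cobordism ring of a point}\label{sect point}

It remains to compute $\Omega(\pt)$. Fix $n\ge1$ and put $Q=\Fil_n/\Fil_{n-1}$, for the filtration of $\Omega(\pt)$. This $\LL$-module is generated by the classes of connected smooth projective varieties of dimension $n$. Our goal is to prove $Q=0$.

Let $Y$ be smooth and projective of pure dimension $d\ge n$. By Lemma \ref{lemma graded}(1), there is a homomorphism
$$\langle Y;-\rangle:\Sym^{d-n}(\Pic Y)\to Q,\qquad L_1\cdots L_{d-n}\mapsto\int_Ye(L_1)\cdots e(L_{d-n}).$$
Inside these brackets we write Picard groups additively, and $\xi$ stands for $\cO(1)$. For $E$ of rank $r$, Lemma \ref{lemma graded}(2) gives
\begin{equation}\label{eq bundle}
\langle\PP(E);\xi^{r-1}f\rangle=\langle Y;f\rangle,\qquad\langle\PP(E);\xi^jf\rangle=0\ \text{ for }j<r-1,
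\end{equation}
where $f\in\Sym(\Pic Y)$ has the appropriate degree.

\begin{prop}\label{prop torsion}
We have $(n+1)!\,Q=0$.
\end{prop}

\begin{proof}
Let $Y$ be connected, smooth and projective of dimension $n$. Since $k$ is infinite, $Y$ embeds in $\PP=\PP^{2n+1}$, with a normal bundle $N$ of rank $r=n+1$. Let $s(E)$ be the operator of Proposition \ref{prop Chern} attached to $\sum_ix_i^r$. It lowers the filtration by $r$. It is additive in exact sequences, so it is defined for classes in $K_0$.

Let $M$ be the blow up of $\PP\times\PP^1$ along $Y\times0$. Its fiber over $0$ is the union of the blow up $\tilde\PP$ and of $P=\PP(N\oplus\cO)$. By Lemma \ref{lemma graded}(1), we have in $\Omega(M)$
$$[\PP\times\infty]\equiv[\tilde\PP]+[P]\mod\Fil_{2n}.$$
Let $\beta\in K_0(M)$ be the class of the structure sheaf of the strict transform of $Y\times\PP^1$. Apply $s(\beta)$ and push forward to $\pt$. We obtain a relation with three terms in $Q$.

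The group $K_0(\PP)$ is generated by line bundles. So the first term is an integer multiple of $\langle\PP;\xi^r\rangle=[\PP^n]$. This vanishes in $Q$, as $[\PP^n]\in\Fil_0$ by Proposition \ref{prop trivial action}. The second term vanishes because the strict transform misses $\tilde\PP$.

The strict transform meets $P$ transversally in the zero section $Y$. This is the zero scheme of a transverse section of $E=N(1)$. So $\beta|_P=\sum_i(-1)^i[\bigwedge^iE^\vee]$. We have the identity
$$\sum_{I\subseteq\{1,\dots,r\}}(-1)^{|I|}\Big(-\sum_{i\in I}x_i\Big)^r=r!\,x_1\cdots x_r.$$
Let $W\to P$ be a tower on which $E$ is flagged, with quotients $x_i$. By Lemma \ref{lemma zero locus} and (\ref{eq bundle}), the third term is
$$r!\,\langle W;\omega x_1\cdots x_r\rangle=r!\,\langle W|_Y;\omega\rangle=r!\,[Y].$$
Hence $r!\,[Y]=0$ in $Q$.
\end{proof}

To prove divisibility, we extend the brackets to varieties with small singular locus, and then to Seifert varieties. A \emph{pair} of dimension $d\ge n$ is a projective scheme $S$ with a smooth open subscheme $S^\circ$ of pure dimension $d$, such that $S-S^\circ$ is empty or has dimension at most $d-n-2$.

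\begin{lemma}\label{lemma pairs}
For each pair of dimension $d$ there is a homomorphism $\langle S;-\rangle:\Sym^{d-n}(\Pic S)\to Q$, equal to the previous one if $S=S^\circ$, with the following properties.
\begin{enumerate}
\item Let $D\subseteq S$ be a closed subscheme such that $(D,D\cap S^\circ)$ is a pair of dimension $d-1$. If $L\in\Pic S$ restricts to $\cO(D\cap S^\circ)^{\otimes w}$, then $\langle S;Lf\rangle=w\langle D;f\rangle$.
\item If $E$ is a bundle of rank $m$ on $S$, then $\langle\PP(E);\xi^{m-1}f\rangle=\langle S;f\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=d-n$. If $r=0$, then $S=S^\circ$ and there is nothing to define. Otherwise let $M_1,\dots,M_r$ be very ample. Call a tuple of sections $s_i$ of $M_i$ \emph{good} if every subfamily of at least $r-1$ of them has its common zero scheme inside $S^\circ$, and is transverse to zero there. Good tuples form an open subset of an affine space, since $S$ is proper. This subset is non-empty by Bertini's theorem. Define $\langle S;M_1\cdots M_r\rangle$ to be the class of the zero scheme of a good tuple.

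If $Y$ is the zero scheme of the sections other than $s_j$, this class equals $\langle Y;M_j\rangle$. So it is the same for two good tuples which differ in one entry. Given good tuples $s$ and $s'$, choose a general tuple $s''$. Replacing the entries of $s$, or of $s'$, one at a time by those of $s''$ produces only good tuples, because each such condition on $s''$ is open and non-empty. So the class is well defined.

The description as $\langle Y;M_j\rangle$, with $Y$ general, shows that the class is additive in each very ample $M_j$. Every line bundle is a difference of very ample ones. So we obtain a symmetric multilinear map, and $\langle S;M_1\cdots M_{r-1}L\rangle=\langle Y;L\rangle$ for any given $L$ and general $Y$.

In (1) and (2) we may assume that $f$ is a product of very ample classes. For (1), general sections also form a good tuple on $D$. So $\langle S;Lf\rangle=\langle Y;L\rangle=w[Y\cap D]=w\langle D;f\rangle$. For (2), a general very ample divisor in $S$ is again a pair, and so is its preimage in $\PP(E)$. By (1) we reduce to $d=n$, where (\ref{eq bundle}) applies.
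\end{proof}

Fix a prime $\ell$. We call a Seifert variety over $\pt$ \emph{admissible} if it is equidimensional and has a period prime to $\ell$.

\begin{lemma}\label{lemma Seifert}
Projective bundles of $\Gm$-equivariant bundles over admissible Seifert varieties are admissible. For each admissible $U$ of dimension $d+1>n$, there is a homomorphism
$$\langle U;-\rangle:\Sym^{d-n}(\Pic^{\Gm}U)\to Q/\ell Q$$
with the following properties.
\begin{enumerate}
\item If all orders equal one, then $\langle U;f\rangle=\langle\bar U;f\rangle$.
\item If $D\subseteq U$ is a smooth invariant divisor, then $\langle U;\cO(D)f\rangle=\langle D;f\rangle$.
\item If $E$ is a bundle of rank $m$ on $\bar U$, then $\langle\PP_U(E);\xi^{m-1}f\rangle=\langle U;f\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a period prime to $\ell$. Each $\cA_v$ has a unique maximal homogeneous ideal. By the graded Nakayama lemma, an equivariant bundle $E$ has a homogeneous basis locally on $\bar U$. The $w$-th power of a basis element becomes invariant after multiplication by a unit.

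This has two consequences. First, the $w$-th power of an equivariant line bundle descends uniquely to $\bar U$. Second, $\PP(E)$ is a Seifert variety of period $w$, whose quotient is $\Proj$ of the algebra of invariants of $\Sym E^\vee$.

Suppose first that the points of order greater than one have codimension at least $n+2$. Then $\bar U$ and its locus of order one form a pair. Put
$$\{U;L_1\cdots L_r\}=w^{-r}\langle\bar U;(wL_1)\cdots(wL_r)\rangle\in Q/\ell Q.$$
This is independent of $w$. By Lemma \ref{lemma pairs}, it satisfies (1)--(3) as long as all varieties involved satisfy the condition on the codimension.

In general, let $U^+=U\times(\PP^1)^{n+2}$, where $\Gm$ acts on each $\PP^1$ with weight one. Non-trivial stabilizers occur only in $U\times\{0,\infty\}^{n+2}$, so $U^+$ satisfies the condition. Let $h_i$ be the class of the divisor $0$ in the $i$-th factor, and define
$$\langle U;f\rangle=\{U^+;h_1\cdots h_{n+2}f\}.$$
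Property (1) follows by cutting with these $n+2$ divisors. Properties (2) and (3) follow from the same properties for $U^+$.
\end{proof}

Let $\tau\in\Pic^{\Gm}U$ be the line bundle whose invariant sections are the functions of degree one.

\begin{lemma}\label{lemma cone}
Let $Y$ be connected, smooth and projective of dimension $n$. Let $J$ be a weighted cone over $Y$ whose weights $w_1,\dots,w_r$ are prime to $\ell$. Then
$$w_1\cdots w_r\,\langle J^\times;\tau^{r-1}\rangle=[Y]\quad\text{in }Q/\ell Q.$$
\end{lemma}

\begin{proof}
Choose a tower of projective bundles $W\to Y$ on which the graded pieces of $\cS_+/\cS_+^2$ are flagged, and let $\omega$ be as in section \ref{sect basic}. Take $N>\dim W$. Put $C=J\times_YW\times\A^N$, where the new coordinates have weight one. By parts (3) and (2) of Lemma \ref{lemma Seifert},
$$\langle J^\times;\tau^{r-1}\rangle=\langle(J\times_YW)^\times;\omega\tau^{r-1}\rangle=\langle C^\times;\omega\tau^{N+r-1}\rangle.$$

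Let $w_1$ be the smallest weight of $J$, so that $\cS_{w_1}=(\cS_+/\cS_+^2)_{w_1}$. The first line subbundle in its flag cuts out a smooth divisor in $C^\times$. The class of this divisor is $w_1\tau+t_1$, with $t_1\in\Pic W$. The divisor has the same form as $C^\times$, with one variable fewer. After $r$ such steps we reach $W\times(\A^N-0)$. So $\Pi=\prod_j(w_j\tau+t_j)$ satisfies
$$\langle C^\times;\Pi g\rangle=\langle W\times\PP^{N-1};g\rangle.$$

Working modulo $\ell$, divide $\tau^{N+r-1}$ by $\Pi$ as a polynomial in $\tau$. The remainder has degree at least $N$ in the $t_j$. It contributes zero, by part (2) of Lemma \ref{lemma Seifert}, since $N$ general very ample divisors in $W$ have empty intersection. The quotient is $(w_1\cdots w_r)^{-1}\tau^{N-1}$ plus terms of lower degree in $\tau$. By (\ref{eq bundle}), it contributes
$$(w_1\cdots w_r)^{-1}\langle W;\omega\rangle=(w_1\cdots w_r)^{-1}[Y].\qedhere$$
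\end{proof}

\begin{prop}\label{prop divisible}
For every prime $\ell$, we have $Q=\ell Q$.
\end{prop}

\begin{proof}
Let $Y$ be connected, smooth and projective of dimension $n$. We will find a weighted cone $J$ over $Y$ with weights less than $\ell$, and an admissible $U$ which contains $J^\times$ as a divisor whose class is divisible by $\ell$ in $\Pic^{\Gm}U$. Then
$$\langle J^\times;\tau^{r-1}\rangle=\langle U;\cO(J^\times)\tau^{r-1}\rangle=0,$$
and $[Y]\in\ell Q$ by Lemma \ref{lemma cone}.

\medskip\noindent Case 1 : $\ell\ne\operatorname{char}k$.

Let $P$ be the scheme of morphisms from the finite \'etale scheme $\mu_\ell$ to $Y$, with $\mu_\ell$ acting by translation. Over an algebraic closure, this is $Y^\ell$ with the cyclic permutation. So $P$ is smooth and projective, with fixed locus $Y$. The action is free on the complement, which is dense because $n\ge1$.

Let $U$ be the result of applying Proposition \ref{prop weighted} to $(P\times\Gm)/\mu_\ell$, with $m=\ell$. Its orders are less than $\ell$, so $(\ell-1)!$ is a period. It contains a divisor $J^\times$ of the required kind, of class $-\ell\tau$.

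\medskip\noindent Case 2 : $\ell=p=\operatorname{char}k$.

Let $J=\Spec_Y\cS$ be the scheme of morphisms from $\Spec k[z]/(z^p)$ to $Y$. For a local function $x$ on $Y$, let $x^{[i]}$ be the function on $J$ which gives the coefficient of $z^i$ in the pull-back of $x$. It has degree $i$. \'Etale coordinates show that $J$ is a weighted cone, in which each of the weights $1,\dots,p-1$ occurs $n$ times.

The derivation $d/dz$ preserves the ideal $(z^p)$. It induces a derivation $\partial$ of $\cS$ of degree one, given by
$$\partial x^{[i]}=(i+1)x^{[i+1]}\quad(i<p-1),\qquad\partial x^{[p-1]}=0.$$
The derivation $\partial^p$ kills the generators, so $\partial^p=0$. Let $\cS'=\ker\partial$. Since $\partial$ is linear over the Frobenius twist of $J$, the scheme $\Spec\cS'$ is of finite type and $\Proj\cS'$ is projective. The map $\pi:J\to\Spec\cS'$ is a finite homeomorphism. Put $U_1=\pi(J^\times)$.

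\medskip\noindent Claim : $U_1$ is an admissible Seifert variety, and locally on $J^\times$ there is a function $s$ of degree $-1$ with $\partial s=1$.

The kernel and image of $\partial$ commute with field extensions, so we may assume that $k$ is algebraically closed. A closed point $\gamma\in J^\times$ is a non-constant jet. Choose $x$ whose pull-back along $\gamma$ has order exactly $i$ in $z$, with $1\le i<p$. Then $u=x^{[i-1]}$ vanishes at $\gamma$, and $\partial u$ does not. The function
$$b=\partial^{p-1}(u^{p-1})\equiv(p-1)!\,(\partial u)^{p-1}\pmod u$$
lies in $\cS'$, has degree $i(p-1)$, and does not vanish at $\gamma$. So $(p-1)\cdot(p-1)!$ is a period of $U_1$. Also, $s=\partial^{p-2}(u^{p-1})/b$ has degree $-1$ and satisfies $\partial s=1$.

By induction on $j\le p$, the module $\ker\partial^j$ is free over $\ker\partial$ with basis $1,s,\dots,s^{j-1}$. For $j=p$ this shows that $J^\times\to U_1$ is finite and faithfully flat. Hence $U_1$ is regular, and so smooth. \hfill$\triangle$

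\medskip
The subsheaf $\mathcal V=\ker\partial^2$ of $\pi_*\cO_{J^\times}$ is an equivariant bundle of rank two on $U_1$. Let $U=\Proj\Sym\mathcal V$, which is admissible by Lemma \ref{lemma Seifert}. Let $X_0,X_1$ be the homogeneous coordinates given by the local basis $1,s$. The inclusion of $\mathcal V$ embeds $J^\times$ in $U$ as the divisor
$$X_1^p-s^pX_0^p=0,$$
where $s^p$ is a function on $U_1$. Another choice of $s$ has the form $s+a$ with $\partial a=0$. It replaces $X_1$ by $X_1+aX_0$, and leaves this expression unchanged. So the expression is a global section of $\cO(p)$ of degree $-p$. The class of $J^\times$ is therefore $p(\xi-\tau)$, as required.
\end{proof}

\begin{thm}\label{thm main}
For every field $k$ and every diagonalizable group scheme $G$ of finite type over $k$, the canonical map $\LL_G\to\Omega^G(\pt)$ is an isomorphism.
\end{thm}

\begin{proof}
By Lemma \ref{lemma finite field} and Theorem \ref{thm relative}, we may assume that $k$ is infinite and $G$ is trivial. Propositions \ref{prop torsion} and \ref{prop divisible} give $Q=(n+1)!\,Q=0$ for every $n\ge1$. Hence $\Omega(\pt)=\Fil_0$. The proof of Lemma \ref{lemma finite field} shows that $[\Spec k']=[k':k]$ for a finite separable extension $k'$. So $\Fil_0$ is the image of $\LL$.

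Finally, $\LL\to\Omega(\pt)$ is injective over any field (section 4.3 in \cite{LM}): its composite with the homomorphism given by Chern numbers is the standard embedding of $\LL$ in $\Z[b_1,b_2,\dots]$.
\end{proof}

\end{document}
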